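\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\A{\mathbb A}
\newcommand\E{\mathcal E}
\newcommand\Al{\mathcal A}
\newcommand\id{\mathrm{id}}
\newcommand\Av{\operatorname{Av}}

\begin{document}

\title{Robust constants of motion for smooth flows and diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed 3-manifold carries an open set of $C^r$ flows, each of which has a nonconstant H\"older continuous invariant function. This holds for all large $r$, including $r=\infty$, and likewise for diffeomorphisms of every closed surface. Thus Thom's conjecture, in the form that generically all continuous invariant functions are constant, is false in high regularity. The proof constructs a class of annulus maps that reproduces itself twice under renormalization.
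\end{abstract}

\subjclass[2020]{37C20, 37C10, 37E20, 37E30}
\maketitle
\tableofcontents

\section{Introduction}
A conserved quantity usually reflects some special structure, and one expects an unconstrained perturbation to destroy it. Our main result is that for continuous conserved quantities this expectation fails on open sets of smooth systems.

\begin{definition}
A \emph{constant of motion} of a flow or diffeomorphism of a closed connected manifold is a continuous real function that is constant on each orbit but is not constant.
\end{definition}

In an unpublished manuscript Thom asserted that a generic vector field has only trivial continuous first integrals. The conjecture is stated for the $C^r$ topology, $1\le r\le\infty$, in \cite{CDS}, where its history is described.

\subsection{Smooth constants of motion: Sard's theorem}
Peixoto \cite{Pe67} showed that a $C^1$-generic flow on a $d$-manifold has no first integral of class $C^d$. Bewley and Ma\~n\'e extended this to every $C^r$ topology (see \cite{CDS}), and Hurley \cite{Hu} treated diffeomorphisms. Cresson, Daniilidis and Shiota \cite{CDS} obtained the $C^1$-generic statement for Lipschitz functions satisfying an o-minimality condition. These arguments rest on versions of Sard's theorem and do not apply to functions that are merely continuous.

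\subsection{Continuous constants of motion: centralizers}
The continuous problem arises in the study of symmetries. Bakker, Fisher and Hasselblatt \cite{BFH} show that a continuous flow commuting with a kinematic-expansive flow $\varphi^t$ has the form $\varphi^{t\tau(\cdot)}(\cdot)$ with $\tau$ continuous and invariant. Leguil, Obata and Santiago \cite{LOS} and Obata \cite{Ob} reach analogous conclusions for $C^1$-generic vector fields. In each case it remains to show that $\tau$ is constant. By \cite{BFH} this is so if there are countably many chain-components and all are transitive. That covers Morse--Smale flows, so Thom's conjecture holds for flows on orientable surfaces \cite{Pe62}.

\subsection{Open sets of systems with a constant of motion}
In the next dimension the conjecture fails on every manifold.

\begin{theorem}\label{t.flows}
There is an integer $s$ such that every closed connected 3-manifold carries a $C^\infty$ vector field with a $C^s$-neighborhood in which every vector field has a H\"older continuous constant of motion.

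In particular, for $s\le r\le\infty$ the $C^r$ flows without a constant of motion are not dense.
\end{theorem}

\begin{theorem}\label{t.maps}
Every closed connected surface carries a $C^\infty$ diffeomorphism with a $C^s$-neighborhood in which every diffeomorphism has a H\"older continuous constant of motion.
\end{theorem}

Each of these systems therefore has uncountably many disjoint compact invariant sets that separate the manifold. KAM theory produces such barriers for conservative perturbations. Here they survive all small perturbations.

\begin{remark}
We do not compute $s$, and the $C^1$-generic version of the conjecture \cite[Conjecture 1]{Ob} is not affected. Our invariant functions are constant on some open sets. We therefore do not decide the weaker conjecture obtained by requiring, as in \cite[Definition 1.1]{CDS}, that a first integral be nonconstant on every open set.
\end{remark}

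Both theorems follow from Theorem \ref{t.renorm}. It provides a finite composition $W$ of annulus maps with this property: if arbitrary small errors are inserted between the factors, then a return map of the result contains two copies of $W$, again with small errors. Iterating gives a devil's staircase.

Several of the ideas come from elsewhere. Realizing a prescribed annulus map as a return map by concatenating local pieces is the method of plugins of Berger, Gourmelon and Helfter \cite{BGH}, the closest earlier work on the dynamical side. A system that carries its own description and simulates itself while correcting errors appears in the work of G\'acs \cite{Ga}; see also \cite{DRS}. Canceling systematic errors by long words in the faulty operations is the principle of dynamically corrected gates in quantum control \cite{VK,KV}. Proposition \ref{p.synth} is a quantitative relative of the controllability results in \cite{AC}. We use no theorem from these papers.

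\section{Background}
Let $\A=\T\times\R$ and $\A_Y=\T\times[-Y,Y]$. We write
\[
V_\phi(x,y)=(x,y+\phi(x)),\qquad S_\psi(x,y)=(x+\psi(y),y),\qquad D_\lambda(x,y)=(x,\lambda y),
\]
and $T_t=V_t$, $R_t=S_t$ for constant $t$. A diffeomorphism of $\R$ acts on $\A$ through the coordinate $y$. The $C^j$ norm is $\|\cdot\|_j$, and $\Phi^*X=(d\Phi)^{-1}X\circ\Phi$.

\begin{notation}
Our objects depend on a large integer $N$, divisible by 10. They often depend on further indices, and estimates are uniform in those. The letters $c,C$ denote positive constants independent of $N$. \emph{An exponent $C$ is absolute}: once $N$ is large, it does not depend on the orders of differentiation, the accuracies, or the sizes of the annuli involved.
\end{notation}

\begin{definition}
A number is \emph{mild} if it is $O(N^\delta)$ for every $\delta>0$, and \emph{negligible} if it is $O(N^{-A})$ for every $A$. A function or vector field is mild or negligible on a set if each of its $C^j$ norms there is. A diffeomorphism or isotopy is mild if all derivatives of positive order of it and of its inverse are mild. We write $\approx$ for equality up to a negligible term.

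A diffeomorphism is \emph{tame on $\A_Y$} if it agrees there with the time-one map of an isotopy from the identity that belongs to a fixed $C^\infty$-bounded family with common compact support.
\end{definition}

We often use a \emph{diagonal argument}. Suppose that for all $\delta,A,j$ and large $N$ an object can be built with bounds $N^\delta$ and errors $N^{-A}$ up to order $j$. Letting $\delta\to0$ and $A,j\to\infty$ slowly with $N$ gives an object with mild bounds and negligible errors.

\subsection*{The alphabet}
The \emph{atoms} are the maps $T_t$, $R_t$, $D_{e^t}$, $S_{ty}$, $V_{t\cos2\pi x}$, $V_{t\sin2\pi x}$ for $|t|\le1$, together with $U_0^{\pm1}$, where
\[
U_0(y)=y+\frac{\epsilon_0}{2\pi}(\cos2\pi y+\cos4\pi y)
\]
and $\epsilon_0$ is a small absolute constant. Each atom is a product of at most two maps of the form
\begin{equation}\label{e.letter}
a=K_a^{-1}V_{\phi_a}K_a,\qquad K_a(x,y)=(x+\alpha_a(y),\chi_a(y)),
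\end{equation}
with $\chi_a$ increasing and with $\phi_a,\alpha_a,\chi_a^{\pm1}$ in fixed compact subsets of $C^\infty$. This is clear for the atoms $V_\phi$. Any other atom $g$ commutes with rotations. Write it as $\chi_0^{-1}(\chi_0g)$, where $\chi_0$ is a fixed diffeomorphism of $\R$ such that $\chi_0$ and $\chi_0g$ move every point up. Each of these two is conjugate to $T_1$ by a map like $K_a$, obtained by extension from a fundamental domain and depending smoothly on $t$.

The \emph{alphabet} $\Al$ consists of the identity $o$, the factors \eqref{e.letter} of $U_0$ and of the atoms with $t=2^{-i}$, $0\le i\le\log^2N$, and the formal inverses of these factors. Its size is mild, and its \emph{letters} are tame on each $\A_Y$.

\begin{definition}
A word $w=a_1\cdots a_\ell$ has the \emph{frames} $w_i=a_i\circ\dots\circ a_1$, with $w_0=\id$, and the \emph{product} $[w]=w_\ell$. The \emph{noisy product} with errors $e_1,\dots,e_\ell$, which are vector fields on $\A$, is
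\[
a_\ell\circ(\id+e_\ell)\circ\dots\circ a_1\circ(\id+e_1).
\]
It equals $[w]$ composed with the maps $w_{i-1}^{-1}\circ(\id+e_i)\circ w_{i-1}$. Its \emph{first-order error} is $\E(w)=\sum_iw_{i-1}^*e_i$. The errors are \emph{systematic} if $e_i=e_{a_i}$ depends only on the letter.
\end{definition}

For systematic errors we have
\begin{equation}\label{e.cocycle}
\E(ww')=\E(w)+[w]^*\E(w').
\end{equation}
By binary expansion of $t$, each atom is negligibly close, on each $\A_Y$, to the product of a word of mild length whose frames lie in a compact family.

\section{Self-correcting words}
\subsection{Writing diffeomorphisms as words}
We need words that create oscillations of frequency $m$ although their frames have Lipschitz constant much smaller than $m$. This gap will make renormalization damp the rough part of an error.

\begin{lemma}\label{l.cascade}
For each $m'\ge1$ there are $k\in2\pi\Z$ with $m'\le k\le Cm'$ and a product $U$ of at most $Ck^C$ atoms $T_t,U_0^{\pm1}$ with the following properties.
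\begin{enumerate}
\item The 1-periodic function $1/U'$ is holomorphic and bounded by $C$ on $|\Im y|<c/k$, and its coefficient of $e^{iky}$ has modulus at least $c/k$.
\item Each partial product moves real points by at most $C$. It is holomorphic on $|\Im y|<c/k$, and there its derivative has modulus between $ck^{-1/6}$ and $Ck^{1/6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a diffeomorphism $u$ of $\R$ \emph{admissible at scale $\varkappa$} if in the coordinate $z=\varkappa y$ it is holomorphic on $|\Im z|<1$ and satisfies
\[
|u-\id-\epsilon_0\Re(w_1+w_2)|\le\epsilon_0^{3/2}
\]
there. Here $w_l$ has supremum norm 1 on $\R$ and spectrum in $[l-0.01,l+0.01]$, and the real part is continued analytically from $\R$. The map $U_0$ is admissible at scale $2\pi$. Given an admissible $u$, we construct one at a finer scale.

Put $v=1/u'$. For $l=1,2$ fix a Schwartz kernel $\kappa_l$ whose Fourier transform is 1 within $0.01$ of $l$ and is supported within $0.02$ of $l$. For small $\epsilon_0$, Bernstein's inequality gives
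\begin{equation}\label{e.band}
\sup|\kappa_l*v|\ge\epsilon_0/4.
\end{equation}
Split $\kappa_l$ into $O(1/\gamma)$ kernels with spectra in intervals of length $\gamma$, a small constant. One of the resulting convolutions has norm at least $c\gamma$. After normalizing and translating it we have $v_l=\alpha_l(z)e^{i\omega_lz}$, where
\[
|\omega_l-l|\le0.02,\qquad|\alpha_l(0)|\ge1/2,\qquad|\alpha_l^{(j)}|\le\gamma^j\text{ on }\R.
\]
The coefficient of the iterated Lie bracket $\operatorname{ad}^p_{v_1\partial_z}(v_2\partial_z)$ has spectrum within $(p+1)\gamma$ of $\omega_2+p\omega_1$. Its value at 0 is
\[
\alpha_1(0)^p\alpha_2(0)\prod_{l=0}^{p-1}i\big(\omega_2+(l-1)\omega_1\big)+O(\gamma).
\]
Take $p=100$ and $p=202$, and fix $\gamma$ so small that both values are bounded away from 0. In the coordinate $z^+=(\omega_2+100\omega_1)z$ the two coefficients, normalized to norm 1, are functions $w_1^+,w_2^+$ with spectra within $0.01$ of 1 and 2.

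The field $\epsilon_0\Re(w_1^++w_2^+)\partial_{z^+}$ is a Lie polynomial, of bounded degree and with bounded coefficients, in real superpositions of translates of $v\partial_z=u^*\partial_z$. The flow of such a translate consists of maps $T_{-b}u^{-1}T_tuT_b$. Replace convolutions by Riemann sums, and apply the Trotter product and commutator formulas. These converge uniformly in $u$ on a smaller strip, since $v$ is uniformly bounded on $|\Im z|<1/2$. We obtain a product $u^+$ of a bounded number of such maps that is within $\epsilon_0^2$ of the time-one map on $|\Im z^+|<2$, and whose partial products are within $C\epsilon_0$ of the identity there. So $u^+$ is admissible, at a scale between $99\varkappa$ and $105\varkappa$.

Iteration from $U_0$ gives products $u_j$ of at most $C^j$ atoms, admissible at scales $\varkappa_j\ge99^j$. Up to translations, a partial product of atoms of $u_{j+1}$ is a partial product of $u_j$ preceded by a map that is $C\epsilon_0$-close to the identity on $|\Im z^+|<2$. By induction, the partial products of $u_j$ are holomorphic on $|\Im y|<1/\varkappa_j$, with derivative between $2^{-j-1}$ and $2^{j+1}$ in modulus. Note that $2^j\le\varkappa_j^{1/6}$. All these maps commute with $T_1$, so inserting factors $T_{\pm1}$ keeps the displacements bounded.

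Let $U=u_j$ for the first $j$ with $\varkappa_j\ge2m'$. The function $\kappa_1*v$ in \eqref{e.band} is a trigonometric polynomial in $y$ with at most $\varkappa_j$ terms, and its largest term provides $k$.
\end{proof}

\begin{proposition}\label{p.synth}
For each $Y$ there is a $Y'$ with the following property. Let $1\le m\le N^2$, and let $g_t$ be an isotopy from the identity, supported in $\A_Y$, that is mild in the coordinates $(mx,my)$. Then there is a word $w$, of length $m^C$ times a mild number, with $[w]\approx g_1$ on $\A_{Y+2}$. Its frames $\Phi$ map $\A_{Y+2}$ into $\A_{Y'}$, and up to mild factors they satisfy
\begin{equation}\label{e.frames}
|\partial^\alpha\Phi|\le m^{|\alpha|-1/2}\quad(|\alpha|\ge1),\qquad|\partial^\alpha(d\Phi)^{-1}|\le m^{C+|\alpha|}.
\end{equation}
\end{proposition}

\begin{proof}
Since $S_y^*\partial_y=\partial_y-\partial_x$, the generator of the isotopy can be written as $X_t=b_1\partial_y+S_y^*(b_2\partial_y)$. Regard each $b_l$ as a compactly supported function on $\R^3$ evaluated at $(\cos2\pi x,\sin2\pi x,y)$. Expand it in a Fourier series on a large cube, antiperiodic in $y$. Up to a negligible error we may truncate at a frequency $m'$ that is a mild multiple of $m$. The terms are multiples of
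\[
\cos(\omega y+\omega'\cos2\pi x+\omega''\sin2\pi x+\vartheta)\,\partial_y,\qquad c\le\omega\le m',\quad|\omega'|,|\omega''|\le m'.
\]
Take $k$ and $U$ from Lemma \ref{l.cascade}. Such a term is $\omega/k$ times the pullback of $\cos(ky+\vartheta)\partial_y$ by $V_{(\omega'\cos2\pi x+\omega''\sin2\pi x)/k}D_{\omega/k}$. In turn, a discrete Fourier sum with $\lceil k\log^2N\rceil$ nodes expresses $\cos(ky+\vartheta)\partial_y$ through translates of $U^*\partial_y$, with negligible aliasing error. Hence on $\A_{Y+3}$
\[
X_t\approx\sum_i\beta_i(t)\Psi_i^*\partial_y,\qquad\Psi_i=UT_bV_\phi D_\lambda\text{ or }UT_bV_\phi D_\lambda S_y,
\]
with $b$ and $\phi$ bounded and $c/k\le\lambda\le1$. In the coordinates $(mx,my)$, the number of summands and the sum of their $C^j$ norms are at most $m^C$ times a mild number. The flow of $\Psi_i^*\partial_y$ is $\Psi_i^{-1}T_t\Psi_i$.

For each $p$ there is a splitting formula of order $p$ \cite{Yo}. It approximates the time-$\tau$ map of a sum of $M$ vector fields by a product of $O_p(M)$ flows of the summands, for times $O_p(\tau)$, with the same Taylor expansion in $\tau$ through order $p$. Apply it with $\partial_t$ as an extra summand and $\tau=m^{-C}N^{-\delta}$. The error of each step is $O(N^{-p\delta/2})$. Taking $p$ large and using the diagonal argument gives a product of flows that is $\approx g_1$, and whose partial products are mild in $(mx,my)$ and stay close to the isotopy.

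Finally, replace atoms by words. Up to a negligible term, each frame is one of these partial products, followed by boundedly many maps from compact families, a contraction $D_\lambda$ with $\lambda\ge c/k$, and at most one partial product of $U$. Lemma \ref{l.cascade}(2) and Cauchy's estimates give \eqref{e.frames} and the bound on the range.
\end{proof}

We call a word \emph{mild on $\A_Y$} if its length is mild and its frames are mild on $\A_Y$, with range in some $\A_{Y'}$. It is \emph{null} if moreover its product is $\approx\id$ there. The case $m=1$ of Proposition \ref{p.synth} gives mild words. In what follows the ranges $Y'$ never depend on the errors that are to be corrected.

\subsection{Reversing an error}
A word can only add errors. We first show how to subtract one.

\begin{lemma}\label{l.neg}
Fix $Y$ and a uniformly mild set of systematic errors. For each two-letter word $z$ with $[z]=\id$ there is a null word $\bar z$, of length independent of $z$, such that $\E(\bar z)\approx-\E(z)$ on $\A_Y$ for all errors in this set.
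\end{lemma}

\begin{proof}
Fix a small $\gamma>0$ and a large integer $k$, and put $m=\lceil N^\gamma\rceil$ and $t=m^k$. Choose an increasing circle diffeomorphism $h$ and a periodic function $\psi$ with $\int1/h'=2$ and $\int\psi'/h'=-4$. Let $H(x,y)=(h(x),y+\psi(x)/t)$. Proposition \ref{p.synth} gives mild words $r,\sigma^\pm,\omega^\pm$ for $R_{1/m},S_y^{\pm1},H^{\pm1}$ on $\A_{Y+2}$.

Let $\Pi$ denote averaging over $x$. For a word $z'$ with product $\approx\id$ put
\[
\Av(z')=(z'r)^m,\qquad\mathcal B(z')=\Av(z)\,\Av\Big(\omega^+\Av\big((\sigma^+)^tz'(\sigma^-)^t\big)\,\omega^-\Big).
\]
By \eqref{e.cocycle}, $\E(\Av(z'))\approx m\Pi(\E(z')+\E(r))$ whenever all $x$-derivatives of $\E(z')$ are bounded by a single power of $N$. This holds at every use below. The operator $\Pi$ commutes with $S_y^*$, which acts on fields independent of $x$ by a constant matrix. So if $\E(z')\approx X$ with $X$ independent of $x$, then
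\[
\E(\mathcal B(z'))\approx m^2BX+\varrho,\qquad B=\Pi H^*(S_y^t)^*.
\]
Here $\varrho$ is independent of $x$ and of $z'$, and is $m^2t^2$ times a mild field.

In the coordinates $(x,ty)$ the operator $B$ is convolution with a fixed compactly supported matrix-valued measure. Its total mass is
\[
B_0=\begin{pmatrix}2&0\\4&1\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix},\qquad\text{and}\qquad B_0^2+B_0+2=0.
\]
Hence $B^2+B+2$ is differentiation in $ty$ followed by convolution with a finite measure. Consider
\[
\sum_{i=0}^{2k}p_i\zeta^i=(\zeta^2+m^2\zeta+2m^4)^k.
\]
The $p_i$ are positive integers, and $\sum p_i(m^2B)^i\varrho$ is $m^{-k^2+O(k)}$ times a mild field. Starting from the empty word $z_{2k+1}=\varnothing$, define
\[
z_i=\mathcal B(z_{i+1})\,\mathcal B(\varnothing)^{p_i-1}.
\]
Then $\E(z_0)\approx\sum p_i(m^2B)^i\varrho$. The word $z_0$ begins with $z$, and we let $\bar z$ be the rest of it.

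Up to mild factors, its length is $m^{O(k)}$, and the $C^j$ norms of its frames and their inverses are $m^{O(jk)}$. Indeed, the nested compositions of rotations, of $H$ and of $S_y^i$ with $i\le t$ have bounded derivatives in $(x,ty)$, and they change $y$ by $O(k/t)$. We may make $\gamma k$ as small and $\gamma k^2$ as large as we like, so the diagonal argument applies.
\end{proof}

\subsection{Systematic errors}
An error that comes from a change of coordinates cannot be removed. We show that every other systematic error can be.

\begin{proposition}\label{p.frozen}
Let $\mathcal G$ be a set of mild size of diffeomorphisms tame on $\A_Y$. There is a $Y'$ such that for all $\delta>0$, $A$ and $j$ there is a $j'$ with the following property. For large $N$ there are words $\theta(g)$, $g\in\mathcal G$, of a common length $\ell\le N^\delta$ such that on $\A_Y$:
\begin{enumerate}[label=\textup{(\roman*)}]
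\item $\|[\theta(g)]-g\|_{j+1}\le N^{-A}$. The frames have range in $\A_{Y'}$, and they and their inverses have derivatives up to order $j+1$ bounded by $N^\delta$.
\item There is a vector field $u(e)$, linear in the systematic error $e=(e_a)_{a\in\Al}$ and independent of $g$, with
\[
\|u(e)\|_j\le N^\delta\|e\|_{j'},\qquad\|\E(\theta(g))-g^*u(e)+u(e)\|_j\le N^{-A}\|e\|_{j'}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
After enlarging $Y$ we may assume that the isotopies are supported in $\A_Y$. Let $\mathfrak E_m$ be the space of systematic errors whose components are trigonometric polynomials of degree at most $m$, with periods 1 and $4Y'$. It suffices to show that for every mild $m$ there are mild words of a common length, and a linear $u(e)$, such that
\begin{equation}\label{e.goal}
[\theta(g)]\approx g,\qquad\E(\theta(g))\approx g^*u-u,\qquad u\text{ is mild},
\end{equation}
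uniformly on the unit ball of $\mathfrak E_m$ for the supremum norm. Indeed, (i) and (ii) then hold on $\mathfrak E_m$ for $m=N^\epsilon$, with some $\epsilon=\epsilon(\delta,A,j)>0$ and all large $N$. Otherwise failures for $\epsilon=1/i$ at values $N_i\to\infty$ would define a mild $m$ contradicting \eqref{e.goal}. A general $e$ can be cut off outside $\A_{Y'}$ and made periodic. Its Fourier tail beyond degree $N^\epsilon$ is as small a power of $N$ as required, times $\|e\|_{j'}$, if $j'$ is large.

So fix a mild $m$. Then $\mathfrak E_m$ has mild dimension.

{\bfseries Step 1: exact inverses.} Apply Lemma \ref{l.neg} on an annulus that contains the ranges of the words used in the later steps. Choose one letter $a$ from each inverse pair, and substitute
\[
o\mapsto oo\,\overline{oo},\qquad a\mapsto o\,\overline{oo}\,a,\qquad a^{-1}\mapsto a^{-1}o\,\overline{aa^{-1}}.
\]
These words have equal length and mild errors. Treating them as letters, we may assume that $\E(o)\approx0$ and $\E(aa^{-1})\approx0\approx\E(a^{-1}a)$. So $\E(ww^{-1})\approx0$ for the formal inverse $w^{-1}$, and words can be padded with $o$.

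For a diffeomorphism $g$ with a mild isotopy supported in $\A_{Y+4}$, let $w_g$ be a word from Proposition \ref{p.synth}. When $g$ depends on parameters we choose it measurably.

{\bfseries Step 2: null words detect everything but a coboundary.} This is a quantitative analog of the fact that derivations of vector fields are inner \cite{Ta}. Consider the functionals $e\mapsto\omega(\E(z)(p))$ on $\mathfrak E_m$, where $|\omega|\le1$, $p\in\A_{Y+3}$, and $z$ runs through a uniformly mild family of null words. Call a functional \emph{observable} if, up to a negligible term, it is a mild multiple of an element of their closed convex hull. We write $\equiv$ for equality modulo vectors with observable components.

Suppose that mild words $w,w'$ represent the same map on a ball of fixed radius $r_0$ about $p$. Then
\begin{equation}\label{e.local}
\E(w)(p)\equiv\E(w')(p).
\end{equation}
To see this, let $z=ww'^{-1}$ and take a tame $\Lambda$, supported in that ball, with $\Lambda(p)=p$ and $d\Lambda(p)=\frac12I$. The word $w_\Lambda zw_\Lambda^{-1}z^{-1}$ is null. By \eqref{e.cocycle} its error at $p$ is $\approx2\E(z)(p)-\E(z)(p)\approx\E(w)(p)-\E(w')(p)$.

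Let $\Lambda_p$ be translates of a fixed compactly supported map, with $\Lambda_p(p+v)=p+v/2$ for $|v|\le1/10$. Put $u_0(p)=\E(w_{\Lambda_p})(p)$, and for tame $g$ put
\[
d(g,p)=\E(w_g)(p)-dg(p)^{-1}u_0(gp)+u_0(p).
\]
If $r_0$ is small, isotopy extension gives uniformly tame maps $g_n$, with $g_0=g$, such that
\[
g_n(p+v)=gp+2^n\big(g(p+2^{-n}v)-gp\big)\qquad(|v|\le r_0).
\]
Near $p$ we have $\Lambda_{gp}\circ g_{n+1}=g_n\circ\Lambda_p$. So \eqref{e.cocycle} and \eqref{e.local} give $d(g_{n+1},p)\equiv2d(g_n,p)$, uniformly in $n$. The vectors $d(g_n,p)$ are uniformly mild. Summing with weights $2^{-n-1}$ gives $d(g,p)\equiv0$.

The function $u_0$ need not be smooth. Let $\tau_v$ be translation by $v$, suitably cut off, and let $\kappa$ be a fixed smooth probability density of small support. Put
\[
u(p)=\int\kappa(v)\big(u_0(p+v)-\E(w_{\tau_v})(p)\big)\,dv.
\]
This field is mild, because the first term is a convolution. Moreover $u(p)-u_0(p)=-\int\kappa(v)d(\tau_v,p)\,dv\equiv0$. Therefore
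\[
\Delta_g=\E(w_g)-g^*u+u
\]
is a mild field whose values on $\A_{Y+1}$ are uniformly observable. Cut it off and expand it in a Fourier series. The coefficients are observable, and a mild number of them suffices. By Carath\'eodory's theorem and a partition of unity, $\Delta_g$ is on $\A_Y$ negligibly close to a sum of mildly many terms
\begin{equation}\label{e.rankone}
\omega(\E(z)(p))\,X.
\end{equation}
Here $X$ is a mild field, independent of $e$ and supported in a small disc.

{\bfseries Step 3: each term \eqref{e.rankone} is the error of a null word.} Let $\mathcal Z$ be the class of errors of null words, regarded as linear functions of $e$ and up to negligible terms. By Step 1 it is closed under sums of mild length, under change of sign, and under $g^*$ for mild $g$, the last by conjugation with $w_g$.

It is also closed under $E\mapsto[X,E]$ for mild compactly supported $X$. Indeed, numerical differentiation gives, for each $k$, integers $n_i$ and $Q$ with
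\[
\sum_{i=0}^kn_i\exp(i\tau X/Q)^*E=\tau[X,E]+O(\tau^{k+1})
\]
up to mild factors. Repeat this sum $1/\tau$ times. The diagonal argument lets us choose $k$ and a mild integer $1/\tau$ for which the remainder is negligible.

Let $E=\E(z)$, and let $X$ be supported in a disc $D$ with center $v_0$. Take mild maps with $g_i(v)=p+i\tau(v-v_0)$ on $D$. On $D$ we have
\[
\sum_{i=1}^k(-1)^{i-1}\binom ki\,i\,g_i^*E=\tau^{-1}E(p)+O(\tau^{k-1}).
\]
By the same diagonal choice, $\mathcal Z$ contains a field that equals the constant $\tau^{-1}E(p)$ on $D$. Bracketing with $\tau\omega(v-v_0)\partial_x$ gives a field equal to $\omega(E(p))\partial_x$ on $D$. Bracketing this with $\frac12x^2\partial_x$ gives $\omega(E(p))x\partial_x$ on $D$. For $X'$ supported in $D$,
\[
[\partial_x,xX']-[x\partial_x,X']=X'+dx(X')\partial_x,
\]
and the right side equals $X$ for a suitable $X'$. So \eqref{e.rankone} belongs to $\mathcal Z$.

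Consequently there is a null word $z_g$ with $\E(z_g)\approx-\Delta_g$ on $\A_Y$. The words $z_gw_g$, padded to a common length, satisfy \eqref{e.goal}.
\end{proof}

\subsection{Slowly varying errors}
Now let $e_a(t)$ depend on a real parameter $t$. If a word $w$ is read starting at time $t$, its first-order error is $\E(w,t)=\sum_iw_{i-1}^*e_{a_i}(t+i-1)$.

\begin{proposition}\label{p.slow}
Proposition \ref{p.frozen} remains true with \textup{(ii)} replaced by the following. If
\begin{equation}\label{e.slow}
\|\partial_t^ie_a(t)\|_{j'}\le N^{-i/2}\qquad(a\in\Al,\ 0\le i\le j'),
\end{equation}
then there are vector fields $u(t)$, independent of $g$ and having every period that $e(\cdot)$ has, with
\[
\|u(t)\|_j\le N,\qquad\|\E(\theta(g),t)-g^*u(t+\ell)+u(t)\|_j\le N^{-A}.
\]
\end{proposition}

\begin{proof}
Take a substitution $\theta$ from Proposition \ref{p.frozen} with very small $\delta$, and suppose that each letter lasts $\ell'\le N^{1/100}$ units of time. Define $e'_g(t)$ to be the error of $\theta(g)$, read from time $t$, minus
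\[
g^*u\big(e(t+\ell\ell')\big)-u\big(e(t)\big).
\]
It is the sum of the remainder in (ii) for $e(t)$ and of terms linear in differences $e(t+\tau)-e(t)$ with $\tau\le\ell\ell'$. Each difference gains a factor $\ell\ell'N^{-1/2}$. So $N^{1/4}e'$ again satisfies \eqref{e.slow}, with $j$ space derivatives and one time derivative fewer.

Compose $4A+8$ such substitutions, the outermost for $\mathcal G$ and the others for $\Al$. Choose them from the outside in. Each is chosen for the range and the number of derivatives that the previous ones require, with accuracy $N^{-2A-10}$ and sufficiently small $\delta$. Then (i) holds for the composition. Now apply the preceding paragraph from the inside out. The coboundary terms telescope along each word, and $u(t)$ is the sum of the fields $u$ from all stages.
\end{proof}

\section{Constants of motion}
We now prove Theorems \ref{t.flows} and \ref{t.maps}, beginning with an outline.

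We construct a word $W$ whose product moves points slowly around a thin annulus. On its way an orbit crosses a sequence of windows, and each window applies one letter to the space of orbits. The windows spell $W$ itself, expanded by two substitutions from Proposition \ref{p.slow}. There are many more windows than letters in $W$, so they have to be made in parallel. Subsections \ref{s.copy}--\ref{s.word} do this by folding the annulus so that many parts of it pass through the same shear.

An error in a letter of $W$ has a rough part and a smooth part. The rough part is damped by rescaling. If the letter is used for folding, the smooth part varies slowly from window to window, and the inner substitution removes it. If the letter is used for a shared shear, the smooth part is nearly the same in consecutive folds, and the outer substitution removes it. This is carried out in Subsection \ref{s.renorm}, and Subsection \ref{s.proof} produces the invariant function.

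\subsection{Circuits and copying}\label{s.copy}
A \emph{move} is a map $g_1$ as in Proposition \ref{p.synth} with $Y=20$, together with its word. Fix an integer $C_0$ such that these words have length at most $N^{C_0}$, and put
\[
L=N^{C_0+3},\qquad Y_0=Y'(20)+1.
\]
We specify moves only where they are used, which is inside $\A_{15}$, and cut them off elsewhere. A dilation by a factor between $N^{-C}$ and $N^C$ is a product of $O(\log N)$ moves with $m=1$.

A \emph{circuit} is a sequence of moves. Its \emph{frames} are the maps obtained by following the exact product of some initial moves with a frame of the word of the next move.

\begin{definition}
A map into $\A$ is \emph{regular} in given source variables if, as a function of them, its derivatives of positive order are mild and the entries of its inverse Jacobian are $N^C$ times mild functions.
\end{definition}

Regularity persists under precomposition with a diffeomorphism that is mild in these variables. It also persists when the variables are multiplied by factors between 1 and $N^C$. By \eqref{e.frames}, the frames of a move are regular in $(mx,my)$.

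We use two identities. Given a function $\mu$ on $\T$, a level $\mu_*$ and a small $\epsilon$, let $\chi$ be a diffeomorphism of $\R$ that is supported within $2\epsilon$ of $\mu_*$ and satisfies $\chi(\mu_*+y)=\mu_*+y/2$ for $|y|\le\epsilon$. Put $M=V_\mu^{-1}\chi V_\mu$. On $\A_\epsilon$ this map is $D_{1/2}$ where $\mu=\mu_*$, and it is the identity where $|\mu-\mu_*|\ge3\epsilon$. So for $|\phi|\le\epsilon/10$ we have on $\A_{\epsilon/10}$
\begin{equation}\label{e.mask}
V_\phi^{-1}M^{-1}V_\phi M=\begin{cases}V_\phi&\text{where }\mu=\mu_*,\\ \id&\text{where }\phi=0\text{ or }|\mu-\mu_*|\ge3\epsilon.\end{cases}
\end{equation}

Next let $\mu_*=1$, $\sigma\ge1$, $|h'|\le10\sigma$ and $|\psi|\le\epsilon/10$. Put
\[
J=S_{-y/\sigma},\qquad Z=(V_hJ)^{-1}S_{-\psi/\sigma}V_hJ.
\]
Suppose that every interval of radius $100\epsilon/\sigma$ in $\T$ has one of these properties:
\begin{itemize}
\item $h'=\sigma$ and $\mu=1$ on it;
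\item $\mu=0$ on it;
\item on it, $h$ stays at distance at least $10\epsilon$ from the support of $\psi$.
\end{itemize}
Then on $\A_{\epsilon/10}$
\begin{equation}\label{e.copy}
Z^{-1}M^{-1}ZM=V_{\mu\cdot(\psi\circ h)}.
\end{equation}
In the first case $V_hJ(x,y)=(x-y/\sigma,h(x))$, so $Z=V_{\psi\circ h}$ and \eqref{e.mask} applies. In the second case $M$ acts trivially, and in the third $Z$ does.

\begin{lemma}\label{l.periodic}
Let $Q\le L^2$ be a power of $N$ and let $m\le N^2$. Let $\phi$ be 1-periodic and mild in the variable $mx$, with $|\phi|\le1$. Then on $\A_{10}$ the map $V_{\phi(Qx)}$ is the product of a circuit with a mild number of moves, whose frames are regular in $(Qmx,y)$.
\end{lemma}

\begin{proof}
Fix 1-periodic functions $h_0,\mu_0$, bounded by 1, with $|h_0'|\le10$ and
\[
h_0(x)=x\ \ (|x|\le0.4),\qquad\mu_0(x)=1\ \ (|x|\le0.2),\qquad\mu_0(x)=0\ \ (0.3\le|x|\le0.5).
\]
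Suppose that $V_{\pm h_0(Qx)}$ and $V_{\pm\mu_0(Qx)}$ have circuits regular in $(Qx,y)$. For $Q=1$ they are single moves.

By a partition of unity and conjugation with rotations, we may assume that $\phi$ is the periodization of a function $\phi_0$ supported in $[-0.1,0.1]$. Let $\lambda=1/(Nm)$. Apply \eqref{e.copy} with $h=h_0(Qx)$, $\mu=\mu_0(Qx)$, $\sigma=Q$, $\psi=\lambda\phi_0$ and a small constant $\epsilon$. The factor $S_{-\psi/Q}$ is a move. Every factor is mild in the coordinates $(Qmx,my)$, and there are boundedly many of them. So all frames are regular in these variables. Conjugation by $D_\lambda$ gives $V_{\phi(Qx)}$, with frames regular in $(Qmx,y)$.

Taking $\phi=\pm h_0(Nx)$ and $\phi=\pm\mu_0(Nx)$ advances the induction from $Q$ to $NQ$. The number of steps is bounded by an absolute constant.
\end{proof}

\subsection{Tables}
The \emph{symbols} are the letters, a marker $\#$, and four placeholders $*_\kappa$. Number them $1,\dots,k$. A \emph{table} is a sequence $t=(t_1,\dots,t_{L/10})$ of symbols in which $\#$ occurs in the first place and nowhere else. Fix $\beta_0$ supported in $(0,1)$, with $0\le\beta_0\le1$ and $\beta_0=1$ on $[\frac14,\frac34]$. Put
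\[
\tau(y)=\sum_it_i\,\beta_0(Ly-i+1).
\]
The \emph{table shear} $S_{\kappa\tau}$ is obtained by applying the maps
\begin{equation}\label{e.code}
T_{-1/L}\circ S_{\kappa t_i\beta_0(L\,\cdot)}\qquad(i=1,\dots,L/10)
\end{equation}
in order, and then $T_{1/10}$.

Let $E^v$ be the flow of a fixed compactly supported field $\zeta(y)\partial_y$ with $\zeta(y)=y$ on $[0,1]$ and $\zeta'\le1$. Then $S_{\kappa'\beta_0(L\,\cdot)}=E^{-\log L}S_{\kappa'\beta_0}E^{\log L}$. So \eqref{e.code} is a circuit of $O(\log N)$ moves with $m=1$. Its word $\gamma_\kappa(t_i)$ has mild length and depends only on $\kappa$ and on the symbol $t_i$. From $\log(E^v)'=\int_0^v\zeta'\circ E^{v'}dv'$ we see by induction that the $j$th derivatives of $E^v$ and of $\log(E^v)'$ are $O(e^{jv})$. Hence the frames of a table shear are regular in $(Lx,Ly)$.

Now extend $\tau$ with period 1 and put
\[
\mu_t(x)=\frac{\tau(x)+(k+1)\,\tau(Lx-\frac12)}{(k+1)^2}.
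\]
The proof of Lemma \ref{l.periodic} applies to the two summands with $m=L$ and $Q=1,L$, if table shears replace the moves $S_{\mp\psi/Q}$. Four amplitudes $\kappa$ occur, and these index the placeholders. Thus $V_{\pm\mu_t}$ is a product of mildly many moves and table shears, with frames regular in $(L^2x,y)$. The moves do not depend on $t$.

Divide $\T$ into $L^2$ equal \emph{cells}. The cell containing the $j$th bump of $\tau(Lx-\frac12)$ within the $i$th bump of $\tau(x)$ has \emph{type} $(t_i,t_j)$. All other cells are \emph{idle}. On the middle half of a cell of type $(a,a')$ we have $(k+1)^2\mu_t=a+(k+1)a'$. On idle cells $(k+1)^2\mu_t\le k$.

Assign a word to each cell as follows:
\begin{itemize}
\item to the type $(a,\#)$, with $a$ a letter, assign $a$;
\item to the type $(*_\kappa,a')$ assign $\gamma_\kappa(a')$;
\item to all other cells assign the empty word.
\end{itemize}
Pad these words with $o$ to a common mild length $\ell_0$, in such a way that their first and last thirds contain only $o$. Let $W(t)$ be their concatenation from left to right. By construction:
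\begin{equation}\label{e.quine}
\parbox{0.85\linewidth}{Up to letters $o$, the word $W(t)$ is obtained from $t$ by deleting $\#$ and replacing each $*_\kappa$ by $\gamma_\kappa(t_1)\cdots\gamma_\kappa(t_{L/10})$.}
\end{equation}

\begin{lemma}\label{l.table}
Let $m\le N^2$. For each type let a function on a cell be given, with values in $[0,1]$ and mild in $L^2mx$. Suppose that outside the middle half of the cell they all agree with one $L^{-2}$-periodic function $\phi_o$ satisfying the same bounds, which is used on the idle cells. Let $\phi$ be the resulting function on $\T$. Then on $\A_{10}$ the maps $V_{\pm\phi}$ are products of mildly many moves and table shears. The moves do not depend on $t$, and the frames are regular in $(L^2mx,y)$.
\end{lemma}

\begin{proof}
Start with $V_{\pm\phi_o}$. For each type, Lemma \ref{l.periodic} gives the periodic shear by the difference between its function and $\phi_o$. Restrict this shear to the cells of that type by \eqref{e.mask}, using $\mu=\mu_t$, $\epsilon=\frac1{10}(k+1)^{-2}$ and a conjugation by $D_{\epsilon/100}$. All factors and their partial products are mild in $(L^2mx,y)$.
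\end{proof}

\subsection{A word that describes itself}\label{s.word}
Suppose we are given a constant $\bar Y$ and two substitutions $\Theta_1,\Theta_2$, which assign to each letter words of lengths $\ell_1,\ell_2\le N^{1/100}$. Let $\nu$ be a large integer constant, and put
\[
n=\nu\ell_1N,\qquad P=nN,\qquad q=L^2\ell_0\ell_2P,\qquad(\xi,\eta)=(qx,Ny).
\]
We subdivide the circle $\xi\in\R/q\Z$ as follows.
\begin{itemize}
\item Each cell consists of $\ell_0$ \emph{segments}. The segments carry the letters of $W(t)$.
\item A segment with letter $a$ consists of $\ell_2$ \emph{teeth} of length $P$, which carry the letters of $\Theta_2(a)$.
\item A tooth with letter $b$ consists of $N^2$ \emph{blocks}. A middle block carries $\Theta_1(b)$, and the others carry $\Theta_1(o)$.
\item A block consists of $\ell_1$ \emph{windows} of length $\nu$, which carry the letters of its word.
\end{itemize}
Fix $\beta$ supported within 1 of $\nu/2$, with $\sum_{j\in\Z}\beta(\xi+j)=1$. With $K_a$ and $\phi_a$ from \eqref{e.letter}, define in the coordinates $(\xi,\eta)$
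\[
p_a(\xi)=\phi_a(\xi)\sum_{\text{window }i\text{ carries }a}\beta(\xi-\nu i),\qquad F=R_1\circ\prod_{a\in\Al}K_a^{-1}V_{p_a}K_a.
\]
We take $\nu$ so large that for points with $|\eta|\le\bar Y$ each summand of $p_a$ acts only inside its own window, at distance more than 100 from the ends.

Near the ends of the windows $F=R_1$, so there the orbits are labeled by $(\xi\bmod1,\eta)\in\A$. An orbit of $R_1V_{\beta\phi_a}$ keeps $\xi\bmod 1$ and rises by $\phi_a(\xi)$ in total, and $K_a$ commutes with $R_1$. Hence \emph{crossing a window with letter $a$ applies $a$ to the label}.

\begin{proposition}\label{p.word}
There is a table $t$ such that $W=W(t)$ is, up to letters $o$, the word of a circuit whose product $f_*$ equals $F$ on $|\eta|\le\bar Y$. On this strip each frame $\Phi$ is regular in $(\xi,\eta)$ and satisfies
\begin{equation}\label{e.zoom}
N^{1/2}\,\partial_{\xi,\eta}^\alpha\Phi\ \text{ is mild for }|\alpha|\ge1.
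\end{equation}
Moreover, $\Phi$ is of one of two kinds.
\begin{enumerate}[label=\textup{\bfseries Kind \arabic*.},leftmargin=*]
\item $\Phi=\Sigma\circ\Xi$, where $\Sigma$ satisfies \eqref{e.zoom} and is regular in $(\xi/N,\eta)$. Within distance 50 of window $i$, and in coordinates translated to that window, $\Xi=\Xi_b(i/N)$. Here $b$ is the letter of the window, and the $\Xi_b(\cdot)$ are periodic families of diffeomorphisms with bounded derivatives in all variables.
\item $\Phi=\Psi\circ\Xi$, where $\Psi$ is a frame of a move with $m=N$ and $\Xi$ is mild in $(\xi,\eta)$. Within distance 50 of a tooth, and in coordinates translated to that tooth, $\Xi$ depends only on the letter of the tooth.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bfseries The circuit.} The final rotation is a move with $m=1$. The maps $K_a^{\pm1}$, cut off outside a bounded range of $\eta$, are moves with $m=N$. It remains to produce $V_{p_a}$.

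Choose $\omega$ supported in $[-1,1]$ with $\sum_l\omega(\cdot-l)=1$. Then $p_a$ is the sum of the $n$ functions
\[
p_{a,l}(\xi)=p_a(\xi)\sum_i\omega(\xi/N-l-ni),\qquad0\le l<n.
\]
Fix $a$ and $l$. The function $p=p_{a,l}$ consists of pieces supported within $N$ of the centers $\xi_0=Nl+Pi$. If these pieces meet the middle blocks, each is determined by the letter $b$ of its tooth. Otherwise all pieces are translates of one another, and we assign $b=o$ to each of them.

Choose intervals $I_b\subset(0,1)$, $b\in\Al$, of length $1/(4|\Al|)$, separated by at least that length from each other and from 0 and 1. Put $N'=40|\Al|N$. About a center $\xi_0$ with letter $b$, define $h$ by rescaling fixed profiles so that:
\begin{itemize}
\item for $|\xi-\xi_0|\le5N$ it is affine with slope $1/N'$ and has image $I_b$;
\item for $5N\le|\xi-\xi_0|\le6N$ it levels off, and it is then constant up to distance $P/8$;
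\item it decays to 0 between the distances $P/8$ and $P/4$, with $\partial_\xi^jh=O(P^{-j})$, and vanishes beyond.
\end{itemize}
Let $\mu$ be $P$-periodic, equal to 1 within $2N$ of the centers and to 0 beyond $3N$. Define $\psi$ on each $I_b$ by $\psi\circ h=p/N$ on the affine part, and set $\psi=0$ elsewhere. This does not depend on $t$.

The hypotheses of \eqref{e.copy} hold with $\sigma=q/N'$ and $\epsilon=10^{-3}N/N'$. The right side of \eqref{e.copy} is $V_p$ in the coordinates $(\xi,\eta)$. The maps $J$ and $\chi$ are moves with $m=1$, and $S_{\mp\psi/\sigma}$ are moves with $m=N$. The maps $V_{\pm\mu}$ and $V_{\pm h}$ come from Lemmas \ref{l.periodic} and \ref{l.table} with $m=\ell_0\ell_2n\le N^2$. Their frames are regular in $(\xi/N,y)$.

{\bfseries The table.} We have written $F$ as a product of fewer than $N^2$ moves and table shears, and the moves do not depend on $t$. Write out the words of the moves. For each table shear write $*_\kappa$, followed by the word of $T_{1/10}$. The resulting string of symbols is independent of $t$, and its length is $O(N^{C_0+2})<L/10$. Put $\#$ in front, pad with $o$, and \emph{let $t$ be this table}. By \eqref{e.quine}, $W(t)$ is the word of our circuit, up to letters $o$.

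{\bfseries The frames.} Let $\Xi_0$ be a product of initial factors $K_a^{\pm1}$ and $V_{p_{a,l}}$. It has the form required of $\Xi$ in Kind 1, since its dependence on the window comes only from the letter and the cutoffs $\omega$. Each factor in \eqref{e.copy} is mild in $(\xi,\eta)$, and near a tooth it is determined by the letter of the tooth. So the frames inside the moves $K_a^{\pm1}$ and $S_{\mp\psi/\sigma}$ are of Kind 2, and \eqref{e.frames} gives \eqref{e.zoom}. The frames of the final rotation are of Kind 1.

Any other frame consists of $\Xi_0$, then an initial part of \eqref{e.copy}, and then a map regular in $(\xi/N,y)$. This gives \eqref{e.zoom}. Within $1.5N$ of a center we have
\[
S_{-\psi/\sigma}V_hJM=V_hJMV_{2p},\qquad S_{\psi/\sigma}V_hJV_{2p}=V_hJV_p,
\]
with $V_p$ and $V_{2p}$ written in $(\xi,\eta)$. So the initial part of \eqref{e.copy} is $\Sigma'V_{jp}$ for some $j\in\{0,1,2\}$, where $\Sigma'$ is described as follows.

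Within $7N$ of a center, $\Sigma'$ is the same product with the shears $S_{\mp\psi/\sigma}$ omitted; beyond $1.5N$ they act trivially anyway. The remaining factors are mild in $(\xi/N,y)$. Beyond $6.5N$ from the centers, $p=0$ and $\Sigma'$ is the product itself. There $M$ is trivial, and the derivatives of $Nh$ with respect to $\xi/N$ are bounded because $P\ge N^2$. So all factors are mild in $(\xi/N,\eta)$ there. Thus the frame is of Kind 1, with $\Xi=V_{jp}\Xi_0$.
\end{proof}

\subsection{Renormalization}\label{s.renorm}
We now make all choices, in this order.
\begin{enumerate}
\item Cut off each letter $a$ outside $\A_{Y_0}$ to a tame map supported in some $\A_{Y_c-1}$, where $Y_c>Y_0+1$. Let $\hat a$ be the product of its two conjugates by $T_{\pm Y_c}$. Put $Y_1=2Y_c+2$.
\item Choose $s$ large compared with the absolute exponents below. Then choose $B$ large compared with $s$, and put $\rho=N^{-B}$ and $A=3B$.
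\item Apply Proposition \ref{p.slow} to the maps $\hat a$ on $\A_{Y_1}$, with $j=s+2$ and a small $\delta$. This gives words $\Theta_2(a)$ for $\hat a$, a range $Y_2-1$ and an order $j_2'$.
\item Apply it to the letters on $\A_{Y_2}$, with $j=j_2'+s+2$ and a still smaller $\delta$. This gives words $\Theta_1(a)$, a range $Y_3-1$ and an order $j_1'$.
\item Choose $Y_3<Y_4<Y_5<\bar Y$, each so large that an orbit of $F$ which meets one of the strips $|\eta|\le Y_3,Y_4,Y_5$ stays well inside the next one while it crosses a window. Then choose $\nu$, and finally $N$ large.
\end{enumerate}

\begin{notation}
Let $W$ be given by Proposition \ref{p.word}. Let $\mathcal U$ be the class of its noisy products whose errors satisfy $\|e_i\|_s\le\rho$ on $\A$. An element is understood to come with its sequence of errors.
\end{notation}

The elements of $\mathcal U$ are diffeomorphisms of $\A$ that preserve its ends. The noisy word of a move is within $\rho N^C$ of that move, and the move is the identity outside $\A_{20}$. So every $f\in\mathcal U$ is close to the identity on $\partial\A_{21}$, and all its noisy partial products map $\A_{21}$ into the interior of $\A_{Y_0}$.

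\begin{theorem}[Self-reproduction]\label{t.renorm}
Every $f\in\mathcal U$ is $C^s$-close to $F$ on $|\eta|\le\bar Y-1$, in the coordinates $(\xi,\eta)$. Its orbits can be labeled at the ends of the windows by points of $\A$ so that the following holds. Orbits starting at $\xi=0$ with labels in $\A_{Y_1-1}$ make a full turn with labels in $\A_{Y_3}$. The resulting return map $G$ satisfies
\[
G=T_{\pm Y_c}\circ f^\pm\circ T_{\mp Y_c}\quad\text{on }T_{\pm Y_c}\A_{21}
\]
for some $f^+,f^-\in\mathcal U$.
\end{theorem}

\begin{proof}
For a map $g$ and a vector field $X$, write $g\sim X$ if
\[
\|X\|_{s+1}\le\rho N^C\qquad\text{and}\qquad\|g-\id-X\|_s\le\rho N^{C-s/4}.
\]
By Taylor's formula, composing at most $N^C$ such maps adds the fields, and inversion changes the sign. Multiplying $g-\id$ by a fixed cutoff multiplies $X$ by it. Conjugation by a map that has, together with its inverse, $C^{s+2}$ norm at most a small power of $N$ pulls $X$ back. The quadratic terms are absorbed because $B$ is large.

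{\bfseries Step 1: one iterate.} Mollification at scale $N^{-1/4}$ splits each error as $e=e^\flat+e^\sharp$, where
\[
\|e^\flat\|_j\le C_j\rho N^{j/4}\quad(j\ge0),\qquad\|e^\sharp\|_j\le C_s\rho N^{-(s-j)/4}\quad(j\le s).
\]
Let $\Phi$ be the frame at which $e$ is inserted, and use the coordinates $(\xi,\eta)$. By \eqref{e.zoom}, $\|e^\sharp\circ\Phi\|_s\le C_s\rho N^{-s/4}$, while $e^\flat\circ\Phi$ is $\rho$ times a mild field. Since $\Phi$ is regular, the map $\Phi^{-1}(\id+e)\Phi$ differs from $\id+\Phi^*e$ by at most $\rho^2N^{Cs}$ in $C^s$. Hence it is $\sim\Phi^*e^\flat$. The differences between the moves and the products of their words are negligible. Therefore
\[
f=F\circ g,\qquad g\sim X^1+X^2,
\]
where $X^1$ and $X^2$ are the sums of the fields $\Phi^*e^\flat$ over the frames of Kinds 1 and 2.

{\bfseries Step 2: one window.} Near an end of a window, placed at $\xi=0$, we have $f=R_1\circ g$. Let $f'$ be obtained by multiplying $g-\id$ by a cutoff that is 0 for $\xi\le-5$ and 1 for $\xi\ge-4$. Then $f'^{15}R_1^{-15}$ conjugates $R_1$ to $f$ near $|\xi|\le2$. Cut it off to a change of coordinates supported in $|\xi|\le8$, and label the orbits by $(\xi\bmod1,\eta)$ in the new coordinates. Do the same at every end.

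This construction, and the crossing of a window, involve a bounded number of the operations listed above. So crossing window $i$, with letter $b$, acts on labels by
\[
b\circ g_i,\qquad g_i\sim\mathcal L_b(X^1_i)+\mathcal L_b(X^2_i).
\]
Here $X_i^1$ and $X_i^2$ are the restrictions to the 50-neighborhood of the window, translated to the origin. The linear operator $\mathcal L_b$ depends only on $b$ and is bounded in each $C^j$.

Let $w$ be the word spelled by all the windows of a segment with letter $a$. By Proposition \ref{p.frozen}(i), $[w]=\hat a+O(N^{C-A})$ on $\A_{Y_1}$. Its frames and their inverses are bounded in $C^{s+2}$ by a small power of $N$, because the blocks $\Theta_1(o)$ are within $N^{-A}$ of the identity. So crossing the segment acts by
\begin{equation}\label{e.segment}
\hat a\circ g,\qquad g\sim\sum_iw_{i-1}^*\mathcal L_{b_i}(X_i^1)+\sum_iw_{i-1}^*\mathcal L_{b_i}(X_i^2).
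\end{equation}

{\bfseries Step 3: errors of Kind 1.} Since $\Sigma$ is regular in $(\xi/N,\eta)$ and satisfies \eqref{e.zoom},
\[
|\partial_\xi^i\partial_\eta^j(\Sigma^*e^\flat)|\le\rho N^{C-i/2}
\]
for any fixed $i,j$ and large $N$. For a real $v$ and any letter $b$, translate $\Sigma^*e^\flat$ by $\nu v$, pull it back by $\Xi_b(v/N)$, and apply $\mathcal L_b$. Summing over the frames of Kind 1 gives a periodic family $e^1_b(v)$ with $e^1_{b_i}(i)=\mathcal L_{b_i}(X^1_i)$. After division by $\rho N^C$ it satisfies \eqref{e.slow} up to order $j_1'$.

Apply Proposition \ref{p.slow} to each block and telescope. The first sum in \eqref{e.segment} becomes $\hat a^*u^1_+-u^1_-+O(\rho N^{C-A})$. Here $u^1_\pm$ are fields of $C^{s+2}$ norm at most $\rho N^C$, attached to the two ends of the segment.

{\bfseries Step 4: errors of Kind 2.} By \eqref{e.frames}, in the coordinates $(x,y)$ we have $|\partial^\alpha(\Psi^*e^\flat)|\le\rho N^{C+|\alpha|}$. For a real $v$ and any letter $b$, translate this field by $v$ teeth, that is, by $vP/q$ in $x$. Pull it back by the map $\Xi$ of a tooth with letter $b$, and sum the contributions of the windows of that tooth as in \eqref{e.segment}. Summing over the frames of Kind 2 gives a periodic family $e^2_b(v)$.

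A derivative in $v$ costs a factor $NP/q\le1/N$. The frames of $\Theta_1$ are bounded by a sufficiently small power of $N$ up to order $j_2'+1$. So after division by $\rho N^C$ this family satisfies \eqref{e.slow} up to order $j_2'$.

Up to $O(\rho N^{C-A})$, the second sum in \eqref{e.segment} is $\E(\Theta_2(a),v)$ for this family, where $v$ is the number of the first tooth. By Proposition \ref{p.slow} it equals $\hat a^*u^2_+-u^2_-+O(\rho N^{C-A})$, with the same bounds as before.

{\bfseries Step 5: conclusion.} At each end of a segment change the labels by $\id+u^1+u^2$. By periodicity this is consistent around the circle. A segment with letter $a$ now acts by $\hat a\circ(\id+e')$, where
\[
\|e'\|_s\le\rho N^{C-s/4}\le\rho/N.
\]
The last inequality is our choice of $s$, which is possible because $C$ is absolute.

The segments spell $W$, and on $T_{\pm Y_c}\A_{Y_0}$ the map $\hat a$ is a translate of $a$. Translate the errors $e'$ back from each of these two annuli and cut them off outside $\A_{Y_0}$. They define $f^\pm\in\mathcal U$. The partial products of $f^\pm$ keep $\A_{21}$ inside $\A_{Y_0}$, so $G$ has the stated form.
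\end{proof}

\subsection{Proofs of Theorems \ref{t.flows} and \ref{t.maps}}\label{s.proof}

\begin{proposition}\label{p.integral}
Every $f\in\mathcal U$ has a H\"older continuous invariant function $h_f\colon\A\to[0,1]$ with $h_f=0$ for $y\le-1$ and $h_f=1$ for $y\ge1$.
\end{proposition}

\begin{proof}
Consider all families $(h_f)_{f\in\mathcal U}$ of functions $\A\to[0,1]$ with these values for $|y|\ge1$, with the supremum metric. Given such a family and $f\in\mathcal U$, put
\[
h'=\tfrac12\big(h_{f^-}\circ T_{Y_c}+h_{f^+}\circ T_{-Y_c}\big).
\]
Let $G_i\colon\A_{Y_1-1}\to\A_{Y_3}$ be the action on labels of the first $i$ windows, for $0\le i<q/\nu$. Its image is an essential annulus. Let $h_i'$ be $h'\circ G_i^{-1}$ on this image, 0 below it and 1 above it.

For a point $p$ with $|\eta|\le Y_5$, let $i$ be the last window end that its orbit has passed, and let $\pi(p)$ be its label there. Put $\tilde h_f(p)=h'_i(\pi(p))$. This is 0 for $\eta\le-Y_4$ and 1 for $\eta\ge Y_4$, and we extend it by these constants. At each point at least one of the two summands of $h'$ has a prescribed value. So $(h_f)\mapsto(\tilde h_f)$ contracts distances by $\frac12$. Let $(h_f)$ be its fixed point.

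Put $d=\sup_f\sup|h_f\circ f-h_f|$. The embedding $G$ is close to the identity on the boundaries of $\A_{Y_1-1}$ and of $T_{\pm Y_c}\A_{21}$. It therefore maps each of the three complementary annuli into a small neighborhood of itself, where $h'$ is constant. With Theorem \ref{t.renorm} this gives $|h'\circ G-h'|\le d/2$.

Along orbits in $|\eta|\le Y_5$ the function $h_f$ changes only at the end of a full turn, and then by at most $d/2$. The circle $\eta=Y_5$ is mapped above $\eta=Y_4$, and hence so is everything above it. The same holds below. So $d\le d/2$, and each $h_f$ is invariant.

By invariance, on sufficiently small balls $h_f$ is either constant or equal to $h'$ composed with a Lipschitz map. The radius of the balls and the Lipschitz constant $K>1$ are uniform in $f$. Let $\omega(r)$ be the supremum of the oscillations of all $h_f$ on sets of diameter $r$. The two summands of $h'$ vary in separated regions, so $\omega(r)\le\frac12\omega(Kr)$ for small $r$. This gives H\"older continuity.
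\end{proof}

\begin{proof}[Proof of Theorem \ref{t.maps}]
The map $f_*$ of Proposition \ref{p.word} is a product of moves. So it is smooth and isotopic to the identity with support in $\A_{20}$. On $\A_{21}$ it is a noisy product of $W$ with negligible errors, one at the first letter of each move. If $f$ is sufficiently $C^s$-close to $f_*$, then $f_*^{-1}f$ can be absorbed in the first error. Hence $f$ agrees on $\A_{20}$ with an element of $\mathcal U$.

Embed $\A_{21}$ in a disc in the given surface, and extend $f_*$ by the identity. The annulus separates the surface. So for $f$ near $f_*$ the function from Proposition \ref{p.integral} extends by 0 on one side and by 1 on the other. The extension is invariant and nonconstant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.flows}]
An isotopy from the identity to $f_*$ defines a smooth vector field on $\T\times\A_{21}$ whose return map to $\{0\}\times\A_{21}$ is $f_*$, and which is the unit rotation of the first factor outside $\T\times\A_{20}$. Embed this thickened torus in a ball in the given manifold, which it then separates. Extend the vector field arbitrarily.

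A $C^s$-close vector field has a return map $f$ that is $C^s$-close to $f_*$. Extend $h_f$ along its orbits. This is well defined and H\"older continuous because $h_f$ is invariant. It equals 0 and 1 near the two components of $\T\times\partial\A_{20}$, so it extends by these constants to a constant of motion on the whole manifold.
\end{proof}

\end{document}
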